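\documentclass[10pt]{amsart}

\usepackage{amsmath,amssymb,amsfonts}
\usepackage{latexsym,amsthm,enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\dist}{dist}

\title[Lattices with primitive local actions]{Finiteness theorems for irreducible lattices with primitive local actions in products of trees}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Glasner conjectured that the covolumes of irreducible lattices with primitive local actions in a product of two trees are bounded away from zero.
Caprace and Le Boudec confirmed this for vertex-transitive lattices whose local actions are $2$-transitive.
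In this paper, we settle the vertex-transitive case in full.
More generally, we prove that a product of finitely many locally finite trees admits only finitely many conjugacy classes
of irreducible lattices having semiprimitive local actions and a given number of orbits of vertices.
We deduce that an irreducible uniform lattice with primitive local actions lies in only finitely many discrete groups of automorphisms.
Thus the infinite ascending chains of irreducible lattices recently discovered by Caprace and Vast have no locally primitive counterpart.
These results all follow from a single explicit bound on vertex stabilizers, valid for products of arbitrary connected graphs of bounded valency.
Its proof is elementary and makes no use of the classification of finite simple groups.
\end{abstract}

\maketitle

\section{Introduction}

Lattices in semisimple Lie groups and lattices on trees differ sharply in how small their quotients can be.
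In a connected semisimple Lie group without compact factors, covolumes are bounded away from zero \cite{KM},
and a lattice lies in only finitely many others \cite{Wang}.
On a regular tree of valency at least three, Bass and Kulkarni \cite{BK} found infinite ascending chains of uniform lattices, so that both statements fail.
Irreducible lattices in products of trees, whose theory was developed by Burger and Mozes \cite{BM1,BM2}, have features of both classes.
Caprace and Vast \cite{CV} have recently shown that they too can form infinite ascending chains, even of vertex-transitive lattices.
Some hypothesis on the local actions is therefore needed, and the natural one is primitivity.
Glasner \cite[Conjecture~1.5]{Glasner} conjectured that under this hypothesis the covolumes are bounded below;
we follow the formulation given in the introduction of \cite{CV}.
The closest earlier results are of three kinds:
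\begin{enumerate}
\item Glasner \cite{Glasner} treated irreducible lattices that are transitive on the squares of a product of two trees of prime valencies.
\item Burger and Mozes \cite{BM3}, and more generally Caprace and Le Boudec \cite{CLB}, proved analogues of Wang's theorem
for uniform lattices with dense projections in a {\em fixed} product of suitable locally compact groups.
\item Caprace and Le Boudec \cite[Theorem~E]{CLB} confirmed the conjecture for vertex-transitive lattices with {\em $2$-transitive} local actions.
\end{enumerate}

We shall replace $2$-transitivity by primitivity, and indeed by semiprimitivity, allow any bounded number of orbits and any number of factors,
and leave the closures of the projections free to vary.
The bound on vertex stabilizers is Theorem~\ref{the: stabilizers}.
The vertex-transitive case of Glasner's conjecture is part of Corollary~\ref{cor: covolume},
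the finiteness of the number of conjugacy classes is Theorem~\ref{the: conjugacy},
and the question of ascending chains is answered by Theorem~\ref{the: overlattices} and its corollary.
We stress that our bounds depend on the number of orbits.
We do not prove Glasner's conjecture in its unrestricted form, and we claim no bound that is independent of that number.

Our references for groups acting on trees are \cite{BL,BM1}.
We recall the definitions that we need.
All graphs are simple, connected and locally finite, and a graph is identified with its set of vertices.
An {\em orbit} on a graph always means an orbit of vertices.
The set of neighbours of $v \in X$ is denoted by $X(v)$ and the closed ball of radius $r$ about $v$ by $B(v,r)$.
To {\em fix} a set is to fix each of its points.
A subgroup of $\Aut(X)$ is {\em discrete} if its vertex stabilizers are finite; equivalently, if some ball is fixed by the identity alone.
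It is a {\em uniform lattice} if in addition it has finitely many orbits.
Products of graphs are Cartesian products, so that $\Aut(X_{1}) \times \ldots \times \Aut(X_{n})$ is a subgroup of $\Aut(X_{1} \times \ldots \times X_{n})$.

A permutation group is {\em semiregular} if its point stabilizers are trivial.
It is {\em semiprimitive} if it is transitive and each of its normal subgroups is transitive or semiregular; see \cite{BerM,PSV}.
Primitive and quasiprimitive groups are semiprimitive.
If a group $G$ acts on $X$ then its {\em local action} at $v$ is the permutation group that the stabilizer $G_{v}$ induces on $X(v)$.
The action is {\em locally transitive}, {\em locally primitive} or {\em locally semiprimitive} if every local action has the corresponding property.\\

\noindent
{\bf Attributions }
The study of the subgroups that fix larger and larger balls goes back to Sims \cite{Sims} and Thompson \cite{Thompson},
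and was brought to products of trees in \cite{Glasner}.
The lemmas of Section~2 are standard and are proved here because we need explicit constants.
In particular, the discreteness of normalizers of uniform lattices may be found in \cite{BK},
and Lemma~\ref{le: local} is a form of the dichotomy for normal subgroups used in \cite{BM1}.
The passage from a bound on the index to finiteness in Theorem~\ref{the: overlattices} is also a familiar one.
The new argument is that of Section~3.
The only substantial result that our proofs quote is a theorem of Macbeath, which is used in Section~4.2 alone.

\section{Groups acting on graphs}

This section concerns actions on a single graph.
They are not assumed to be faithful, since the groups to which the results will be applied act on two graphs at once.
Throughout, $d \geq 2$ is an integer.

\subsection{Counting orbits}

We collect first what follows from a bound on the number of orbits.

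\begin{lemma}\label{le: orbits}
Let $H$ act with at most $k$ orbits on a graph $X$ of valency at most $d$, and let $v \in X$.
\begin{enumerate}

\item Every vertex is at distance at most $k-1$ from the orbit $Hv$.

\item The set $\Sigma = \{h \in H \colon \dist(v,hv) \leq 2k-1 \}$ generates $H$.

\item Some subgroup of $H$ generated by at most $kd$ elements has the same orbits as $H$.

\item A subgroup of index $j$ in $H$ has at most $jk$ orbits.

\item If $H_{v}$ is finite and $J \leq H$ has at most $m$ orbits, then $\left| H : J \right| \leq m \left| H_{v} \right|$.

\end{enumerate}
\end{lemma}
\begin{proof}
(1) The distance to $Hv$ is constant on orbits.
The vertices of a shortest path to $Hv$ therefore lie in distinct orbits.

(2) Let $h \in H$.
If $hv = v$ then $h \in \Sigma$.
Otherwise, let $v = y_{0}, \ldots, y_{l} = hv$ be a path.
By (1), we may choose $h_{i} \in H$ with $\dist(y_{i},h_{i}v) \leq k-1$, where $h_{0} = 1$ and $h_{l} = h$.
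Each $h_{i}^{-1}h_{i+1}$ belongs to $\Sigma$, and their product is $h$.

(3) Let $F$ be maximal among the connected sets of vertices whose members lie in distinct orbits.
Then $\left| F \right| \leq k$.
By maximality, for each neighbour $y$ of a vertex of $F$ there is $h_{y} \in H$ such that $y \in h_{y}F$.
Let $\Delta$ be generated by these elements, of which there are at most $kd$.
The set $\Delta F$ contains the neighbours of each of its vertices, and so $\Delta F = X$.
Thus $\Delta$ has at most $\left| F \right|$ orbits, whereas $H$ has at least $\left| F \right|$.

(4) Each orbit of $H$ is a union of at most $j$ orbits of the subgroup.

(5) The double cosets $JhH_{v}$ correspond to the orbits of $J$ on $Hv$, and so there are at most $m$ of them.
Each is a union of at most $\left| H_{v} \right|$ cosets of $J$.
\end{proof}

For positive integers $k$ and $s$, put
$$\kappa(d,k,s) = k \cdot (q!)^{(q!)^{kd}} \quad \mbox{ where } q = d^{s}.$$
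The point of the next result is that its bound does not involve $r$.

\begin{proposition}\label{prop: deeper}
Let $H$ act on graphs $X$ and $Y$, both of valency at most $d$.
Suppose that $H$ has at most $k$ orbits on $X$ and fixes a ball $B(w,r)$ of $Y$.
Then the subgroup of $H$ that fixes $B(w,r+s)$ has at most $\kappa(d,k,s)$ orbits on $X$.
\end{proposition}
\begin{proof}
By part (3) of Lemma~\ref{le: orbits}, there is a subgroup $\Delta \leq H$, generated by at most $kd$ elements, with at most $k$ orbits on $X$.
Each vertex of $B(w,r+s)$ lies on a sphere of radius at most $s$ about a vertex of $B(w,r)$.
Such a sphere is invariant under $\Delta$ and has at most $q = d^{s}$ vertices.
Thus the action of $\Delta$ on any one of its orbits in $B(w,r+s)$ is described by a homomorphism from $\Delta$ to $\Sym(q)$.

There are at most $(q!)^{kd}$ homomorphisms from $\Delta$ to $\Sym(q)$.
The intersection $\Delta_{0}$ of their kernels has index at most $(q!)^{(q!)^{kd}}$ in $\Delta$, and it fixes $B(w,r+s)$.
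By part (4) of Lemma~\ref{le: orbits}, the group $\Delta_{0}$ has at most $\kappa(d,k,s)$ orbits on $X$.
So too does any group containing it.
\end{proof}

\subsection{Normalizers and local actions}

A bound on the number of orbits of a discrete group also controls its normalizer.

\begin{lemma}\label{le: normalizer}
Let $N \leq \Aut(X)$ have at most $k$ orbits, and suppose that the identity is the only element of $N$ that fixes $B(v,t)$.
If $g \in \Aut(X)$ normalizes $N$ and fixes $B(v,2k-1+t)$ then $g = 1$.
In particular, the normalizer of a uniform lattice is discrete.
\end{lemma}
\begin{proof}
Let $h \in N$ satisfy $\dist(v,hv) \leq 2k-1$, and let $y \in B(v,t)$.
Both $y$ and $hy$ are fixed by $g$.
Thus $ghg^{-1}y = hy$.
It follows that the element $h^{-1}ghg^{-1}$ of $N$ fixes $B(v,t)$, and so it is the identity.
By part (2) of Lemma~\ref{le: orbits}, we deduce that $g$ centralizes $N$.
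Since $g$ fixes $B(v,k-1)$, it now fixes $hB(v,k-1)$ for every $h \in N$.
These balls cover $X$ by part (1) of the same lemma.
\end{proof}

The two alternatives in the definition of semiprimitivity have the following consequences for the graph as a whole.

\begin{lemma}\label{le: local}
Let $G$ act on a graph $X$ that has at least one edge and valency at most $d$, and let $H \leq G$.
\begin{enumerate}

\item If every local action of $H$ is semiregular, then an element of $H$ that fixes two adjacent vertices acts trivially on $X$.

\item Suppose that $G$ is locally transitive and that, for some vertex $v$, the local action of $H$ is transitive at every vertex of $Gv$.
Then $H$ has at most $d+1$ orbits.

\end{enumerate}
\end{lemma}
\begin{proof}
(1) An element of $H$ that fixes a vertex $y$ and one neighbour of $y$ must fix all the neighbours of $y$.
The claim follows because $X$ is connected.

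(2) Let $u$ be a neighbour of $v$, let $Z = Hu$, and let $Z'$ be the set of neighbours of vertices of $Z$.
Since $G_{u}$ is transitive on $X(u)$, we have $X(u) \subseteq Gv$ and so $Z' \subseteq Gv$.
Let $y \in Z'$.
Then $H_{y}$ is transitive on $X(y)$, and $X(y)$ meets $Z$.
Hence $X(y) \subseteq Z$.
Thus $Z \cup Z'$ contains the neighbours of each of its vertices, and so it is the whole of $X$.
It follows that every orbit of $H$ meets $B(u,1)$.
\end{proof}

\section{Lattices in a product of two graphs}

We come now to the main argument.
In this section, $X$ and $Y$ are graphs of valency at most $d$ and
$$\Gamma \leq \Aut(X) \times \Aut(Y)$$
is a uniform lattice with at most $m$ orbits on $X \times Y$.
It acts on each factor through the corresponding projection.
The letter $v$ will denote a vertex of $X$ and the letter $w$ a vertex of $Y$.
The stabilizer $\Gamma_{(v,w)} = \Gamma_{v} \cap \Gamma_{w}$ is finite, although $\Gamma_{v}$ and $\Gamma_{w}$ need not be.
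The local action of $\Gamma$ on $X$ at $v$ is denoted by $L(v)$.

\subsection{Stationary radii}

We shall filter $\Gamma$ by means of balls in $Y$ and observe the effect in $X$.
For $r \geq 0$, let $\Gamma(w,r)$ be the subgroup of $\Gamma$ that fixes $B(w,r)$.
It is a normal subgroup of $\Gamma(w,0) = \Gamma_{w}$.
Define
$$M_{r}(v,w) \leq L(v)$$
to be the local action of $\Gamma(w,r)$ on $X$ at $v$.
We say that $r$ is {\em stationary} if $M_{r}(v,w) = M_{r+1}(v,w)$ for all $(v,w) \in X \times Y$.

There is no reason in general for $M_{r}(v,w)$ to be normal in $L(v)$, because the elements of $\Gamma_{v}$ move $w$.
The next lemma shows that it is nevertheless normal for all but a bounded number of values of $r$.

\begin{lemma}\label{le: stationary}\mbox{}
\begin{enumerate}

\item If $\dist(w,w') \leq 1$ then $M_{r+1}(v,w) \leq M_{r}(v,w')$.

\item For $\gamma \in \Gamma$, the bijection from $X(v)$ to $X(\gamma v)$ induced by $\gamma$ carries $M_{r}(v,w)$ onto $M_{r}(\gamma v,\gamma w)$.

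\item At most $m \log_{2}(d!)$ values of $r$ fail to be stationary.

\item If $r$ is stationary then $M_{r}(v,w)$ does not depend on $w$, and it is a normal subgroup of $L(v)$.

\end{enumerate}
\end{lemma}
\begin{proof}
(1) We have $B(w',r) \subseteq B(w,r+1)$, and so $\Gamma(w,r+1) \leq \Gamma(w',r)$.

(2) Conjugation by $\gamma$ takes $\Gamma(w,r)_{v}$ onto $\Gamma(\gamma w,r)_{\gamma v}$.

(3) Choose one vertex $(v,w)$ from each orbit of $\Gamma$ on $X \times Y$, and let $\pi_{r}$ be the product of the corresponding orders $\left| M_{r}(v,w) \right|$.
Then $\pi_{0} \leq (d!)^{m}$, and $\pi_{r+1}$ divides $\pi_{r}$ by (1).
If $r$ is not stationary then, by (2), one of the chosen groups becomes strictly smaller in passing from $r$ to $r+1$.
Thus $\pi_{r+1} \leq \pi_{r}/2$.
This can happen at most $m \log_{2}(d!)$ times.

(4) Let $w$ and $w'$ be adjacent.
By (1), we have
$$M_{r}(v,w) = M_{r+1}(v,w) \leq M_{r}(v,w'),$$
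and the reverse inclusion holds by symmetry.
Since $Y$ is connected, the first claim follows.
Now let $\gamma \in \Gamma_{v}$.
By (2), the permutation of $X(v)$ induced by $\gamma$ conjugates $M_{r}(v,w)$ to $M_{r}(v,\gamma w)$, which we have just shown to be the same group.
\end{proof}

Let us say that $r$ is {\em terminal} if $M_{r}(v,w)$ is semiregular for all $(v,w) \in X \times Y$.
Part (2) of the following lemma is the only place where we use the non-discreteness of the projection.

\begin{lemma}\label{le: terminal}
Suppose that the projection of $\Gamma$ to $\Aut(X)$ is locally semiprimitive and is not discrete.
\begin{enumerate}

\item If $r$ is stationary but not terminal, then $\Gamma(w,r)$ has at most $d+1$ orbits on $X$, for every $w$.

\item Some value of $r$ is terminal.

\end{enumerate}
\end{lemma}
\begin{proof}
Observe that $X$ is infinite, since it has a non-discrete group of automorphisms.

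(1) By part (4) of Lemma~\ref{le: stationary}, we may write $M_{r}(v)$ for $M_{r}(v,w)$, and this is a normal subgroup of $L(v)$.
For some $v$ it is not semiregular.
Since $L(v)$ is semiprimitive, it is then transitive.
By part (2) of Lemma~\ref{le: stationary}, the group $M_{r}(\gamma v)$ is transitive for every $\gamma \in \Gamma$.
Thus, whatever the choice of $w$, the local action of $\Gamma(w,r)$ is transitive at every vertex of $\Gamma v$.
We may now apply part (2) of Lemma~\ref{le: local}.

(2) Let $K$ be the kernel of the action of $\Gamma$ on $Y$.
For fixed $(v,w)$, the groups $\Gamma(w,r)_{v}$ form a descending chain inside the finite group $\Gamma_{(v,w)}$, and their intersection is $K_{v}$.
Since $K$ is normal in $\Gamma$ and there are only finitely many orbits on $X \times Y$, there is an $r_{0}$ such that
$$\Gamma(w,r)_{v} = K_{v} \mbox{ for all } r \geq r_{0} \mbox{ and all } (v,w).$$
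Thus $r_{0}$ is stationary, and $M_{r_{0}}(v,w)$ is the local action of $K$ at $v$.

Suppose that $r_{0}$ is not terminal.
As in the proof of (1), the local action of $K$ is transitive at every vertex of some orbit $\Gamma v$.
By part (2) of Lemma~\ref{le: local}, the group $K$ has finitely many orbits on $X$.
It acts faithfully on $X$ and its vertex stabilizers are finite, and so it is a uniform lattice in $\Aut(X)$.
It is normalized by the projection of $\Gamma$.
By Lemma~\ref{le: normalizer}, that projection is discrete, which is a contradiction.
\end{proof}

\subsection{The bound}

We have no control at this stage over the least terminal radius, and we shall not need any.
What matters is that it cannot be far beyond a radius at which the number of orbits is known to be small.
Define
$$\rho(d,m) = 2\kappa(d,k,s) \quad \mbox{ where } k = \max\{m,d+1\} \mbox{ and } s = \lfloor m \log_{2}(d!) \rfloor + 1.$$

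\begin{theorem}\label{the: main}
Let $X$ and $Y$ be graphs of valency at most $d$, and let $\Gamma \leq \Aut(X) \times \Aut(Y)$ be a uniform lattice with at most $m$ orbits on $X \times Y$.
Suppose that the projection of $\Gamma$ to $\Aut(X)$ is locally semiprimitive and is not discrete.
If an element of $\Gamma$ fixes a vertex of $Y$ and a ball of radius $\rho(d,m)$ in $X$, then it acts trivially on $X$.
\end{theorem}
\begin{proof}
Let $k$ and $s$ be as above, and put $\kappa = \kappa(d,k,s)$.
Let $\gamma \in \Gamma$ fix the vertex $w$ and the ball $B(v,2\kappa)$.
By part (2) of Lemma~\ref{le: terminal}, there is a least terminal radius $R$.

We claim that there is an $r \geq 0$ such that $r + s \geq R$ and $\Gamma(w,r)$ has at most $k$ orbits on $X$.
Suppose first that $R \leq s$.
Two vertices $v_{1},v_{2}$ of $X$ lie in the same orbit of $\Gamma_{w}$ precisely when $(v_{1},w)$ and $(v_{2},w)$ lie in the same orbit of $\Gamma$.
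Thus $\Gamma_{w}$ has at most $m$ orbits on $X$, and we may take $r = 0$.
Suppose now that $R > s$.
By part (3) of Lemma~\ref{le: stationary}, one of the $s$ numbers $R-s, \ldots, R-1$ is stationary; call it $r$.
It is not terminal, by the minimality of $R$.
By part (1) of Lemma~\ref{le: terminal}, the group $\Gamma(w,r)$ has at most $d+1$ orbits on $X$.
This proves the claim.

By Proposition~\ref{prop: deeper}, the group $\Gamma(w,r+s)$ has at most $\kappa$ orbits on $X$.
It is contained in $\Gamma(w,R)$.
Hence the image $N$ of $\Gamma(w,R)$ in $\Aut(X)$ also has at most $\kappa$ orbits.
Since $R$ is terminal, every local action of $N$ is semiregular.
By part (1) of Lemma~\ref{le: local}, the identity is the only element of $N$ that fixes $B(v,1)$.

Finally, $\gamma$ fixes $w$ and so normalizes $\Gamma(w,R)$.
Its image in $\Aut(X)$ therefore normalizes $N$ and fixes $B(v,2\kappa)$.
By Lemma~\ref{le: normalizer} with $t = 1$, that image is the identity.
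\end{proof}

\begin{remark}
{\em Nothing has been assumed about the action on $Y$, and so we cannot expect a bound on the whole of $\Gamma_{(v,w)}$.
Indeed, let $\Lambda_{1} < \Lambda_{2} < \ldots$ be an infinite ascending chain of uniform lattices on a regular tree $T$, as in \cite{BK}.
If $\Gamma$ satisfies the hypotheses of the theorem, then so do the groups $\Gamma \times \Lambda_{i}$ acting on $X \times (Y \times T)$,
with values of $d$ and $m$ that do not depend on $i$.
Their vertex stabilizers are unbounded.}
\end{remark}

\section{Irreducible lattices}

We now apply Theorem~\ref{the: main} to each factor in turn.
Let $X_{1}, \ldots, X_{n}$ be graphs of valency at most $d$, where $n \geq 2$, and put
$$A = \Aut(X_{1}) \times \ldots \times \Aut(X_{n}).$$
Following \cite{CV}, we call a uniform lattice $\Gamma \leq A$ {\em irreducible} if none of its projections to the factors $\Aut(X_{i})$ is discrete.
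We call it {\em locally primitive}, or {\em locally semiprimitive}, if each of these projections is.
Observe that this is a condition on the projections.
The finite vertex stabilizers of $\Gamma$ itself may well act intransitively on the edges at a vertex.

\subsection{Stabilizers and covolumes}

Define
$$\beta(n,d,m) = \left( (d^{\rho+1})! \right)^{n} \quad \mbox{ where } \rho = \rho(nd,m).$$

\begin{theorem}\label{the: stabilizers}
Let $\Gamma \leq A$ be an irreducible, locally semiprimitive uniform lattice with at most $m$ orbits on $X_{1} \times \ldots \times X_{n}$.
Then every vertex stabilizer of $\Gamma$ has order at most $\beta(n,d,m)$.
\end{theorem}
\begin{proof}
Let $x = (v_{1}, \ldots, v_{n})$ be a vertex and let $\gamma \in \Gamma_{x}$ fix each of the balls $B(v_{i},\rho)$.
Given $i$, take $X = X_{i}$ and let $Y$ be the product of the remaining factors.
Both graphs have valency at most $nd$.
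By Theorem~\ref{the: main}, the element $\gamma$ acts trivially on $X_{i}$.
This holds for every $i$, and so $\gamma = 1$.
Thus $\Gamma_{x}$ embeds in the direct product of the symmetric groups on these $n$ balls, each of which has at most $d^{\rho+1}$ vertices.
\end{proof}

The {\em covolume} of a uniform lattice $\Gamma \leq A$ is
$$\Vol(\Gamma) = \sum_{x} \frac{1}{\left| \Gamma_{x} \right|},$$
where $x$ runs over representatives of the orbits.
When the $X_{i}$ are regular trees, this is its covolume for the Haar measure on $A$ that gives a vertex stabilizer measure one; see \cite{BL}.

\begin{corollary}\label{cor: covolume}
Let $X_{1}, \ldots, X_{n}$ be trees of valency at most $d$, and let $\Gamma \leq A$ be an irreducible, locally semiprimitive uniform lattice.
\begin{enumerate}

\item If $\Gamma$ has at most $m$ orbits then $\Vol(\Gamma) \geq 1/\beta(n,d,m)$.

\item If $\Gamma$ is vertex-transitive then $\Vol(\Gamma) \geq 1/\beta(n,d,1)$.
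In particular, Glasner's conjecture holds for vertex-transitive lattices.

\item Suppose that $\Gamma$ is transitive on the $n$-dimensional cubes of the product,
or that each $\Gamma_{x}$ is transitive on the edges at $x$ in each of the $n$ directions.
Then $\Vol(\Gamma) \geq 1/\beta(n,d,2^{n})$.

\end{enumerate}
\end{corollary}
\begin{proof}
Claims (1) and (2) are immediate from Theorem~\ref{the: stabilizers}.

(3) In the first case, every orbit contains a vertex of one fixed cube.
In the second, two vertices that are two steps apart in a single direction lie in the same orbit.
It follows that the orbit of a vertex depends only on the parities of the distances of its $n$ coordinates from fixed base points.
In both cases, there are at most $2^{n}$ orbits.
\end{proof}

\begin{remark}
{\em Irreducibility plays an essential part in the proof.
For a direct product of lattices on trees, a bound of this kind is the Goldschmidt--Sims problem for a single tree, discussed in \cite{Glasner}.
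We neither use nor prove anything about that problem.}
\end{remark}

\subsection{Conjugacy classes}

In this subsection, the graphs $X_{i}$ are trees.
We regard their product $P$ as a cube complex, which is simply connected.
Distances between vertices are still measured in the $1$-skeleton.
We shall need the following theorem from \cite{Macbeath}; see also Theorem~I.8.10 of \cite{BH}.

\begin{theorem}[Macbeath]\label{the: macbeath}
Let a group $\Gamma$ act by homeomorphisms on a path-connected and simply connected space $P$.
Let $U$ be a path-connected open set such that $\Gamma U = P$, and put $S = \{s \in \Gamma \colon U \cap sU \neq \emptyset \}$.
Then $\Gamma$ has a presentation with one generator $[s]$ for each $s \in S$,
and one relation $[s][t] = [st]$ for each pair $s,t \in S$ such that $U \cap sU \cap stU \neq \emptyset$.
\end{theorem}

\begin{proposition}\label{prop: types}
For all $m$ and $b$, there are only finitely many conjugacy classes of subgroups of $A$
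that have at most $m$ orbits and whose vertex stabilizers have order at most $b$.
\end{proposition}
\begin{proof}
Choose a vertex $o$, and let $U$ be the union of the open stars of the vertices in $B(o,m-1)$.
This is a path-connected open set and a finite union of open cubes.
Let $\Gamma$ be a subgroup of the given kind.
By part (1) of Lemma~\ref{le: orbits}, the open star of every vertex lies in a translate of $U$.
Thus $\Gamma U = P$.

Let $S$ be as in Theorem~\ref{the: macbeath}.
If $s \in S$ then some cube has a vertex in $B(o,m-1)$ and a vertex in $B(so,m-1)$, and so $\dist(o,so) \leq 2m+n$.
It follows that $\left| S \right| \leq b \left| B(o,2m+n) \right|$,
and that the restriction of $s$ to $U$ belongs to a finite set of maps that does not depend on $\Gamma$.
By the {\em type} of $\Gamma$ we mean the following data, taken up to a bijection of $S$:
the set $S$, the restriction to $U$ of each element of $S$, and the set of triples $(s,t,st)$ that occur in the relations of Theorem~\ref{the: macbeath}.
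There are only finitely many types.
It is therefore enough to prove that two groups $\Gamma$ and $\Gamma'$ of the same type are conjugate.

By Theorem~\ref{the: macbeath}, the bijection from $S$ to $S'$ extends to an isomorphism $\phi \colon \Gamma \rightarrow \Gamma'$.
Define $f \colon P \rightarrow P$ by
$$f(\gamma u) = \phi(\gamma)u \quad \mbox{ for } \gamma \in \Gamma \mbox{ and } u \in U.$$
To see that $f$ is well-defined, suppose that $\gamma u = \delta u'$.
Then $s = \delta^{-1}\gamma$ belongs to $S$ and $su = u'$.
Since $s$ and $\phi(s)$ agree on $U$, we get $\phi(\gamma)u = \phi(\delta)u'$.
The same construction applied to $\phi^{-1}$ gives an inverse for $f$.

On the open set $\gamma U$, the map $f$ agrees with the element $\phi(\gamma)\gamma^{-1}$ of $A$.
Thus $f$ is continuous, and it maps each edge to an edge in the same direction; so too does its inverse.
Two vertices have the same $i$th coordinate precisely when they are joined by a path having no edge in the $i$th direction.
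Hence $f$ acts coordinate by coordinate on the vertices, and so is an element of $A$.
By construction, $f\gamma = \phi(\gamma)f$ for all $\gamma \in \Gamma$.
We have proved that $\Gamma' = f\Gamma f^{-1}$.
\end{proof}

Combining this proposition with Theorem~\ref{the: stabilizers}, we obtain the following.

\begin{theorem}\label{the: conjugacy}
Let $T_{1}, \ldots, T_{n}$ be trees of bounded valency and let $m \geq 1$.
The group $\Aut(T_{1}) \times \ldots \times \Aut(T_{n})$ has only finitely many conjugacy classes of
irreducible, locally semiprimitive uniform lattices with at most $m$ orbits.
\end{theorem}

\subsection{Overlattices}

We return to arbitrary graphs $X_{i}$.
No hypothesis on the number of orbits appears in the next theorem, because that number cannot increase on passing to a larger group.

\begin{theorem}\label{the: overlattices}
Let $\Gamma \leq A$ be an irreducible uniform lattice.
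\begin{enumerate}

\item Only finitely many locally semiprimitive discrete subgroups of $A$ contain $\Gamma$.

\item If $\Gamma$ is locally primitive, then only finitely many discrete subgroups of $A$ contain $\Gamma$.

\end{enumerate}
\end{theorem}
\begin{proof}
(1) Let $\Gamma$ have $m$ orbits, and let $\Lambda$ be a locally semiprimitive discrete subgroup of $A$ containing $\Gamma$.
Then $\Lambda$ has at most $m$ orbits.
Its projections contain those of $\Gamma$, and so it is irreducible.
By Theorem~\ref{the: stabilizers} and part (5) of Lemma~\ref{le: orbits}, the index of $\Gamma$ in $\Lambda$ is at most
$$j = m\beta(n,d,m).$$
The core $\Gamma_{0}$ of $\Gamma$ in $\Lambda$ therefore has index at most $j!$ in $\Gamma$.
By part (2) of Lemma~\ref{le: orbits}, the group $\Gamma$ is finitely generated.
Hence there are only finitely many possibilities for $\Gamma_{0}$.

Each such $\Gamma_{0}$ is a uniform lattice.
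By Lemma~\ref{le: normalizer}, its normalizer $N$ in $A$ is discrete.
By part (5) of Lemma~\ref{le: orbits}, the group $N/\Gamma_{0}$ is finite.
Since $\Gamma_{0} \leq \Lambda \leq N$, only finitely many groups $\Lambda$ give rise to the same $\Gamma_{0}$.

(2) A permutation group that contains a primitive group is primitive.
Thus every subgroup of $A$ containing $\Gamma$ is locally primitive, and (1) applies.
\end{proof}

\begin{corollary}\label{cor: chains}\mbox{}
\begin{enumerate}

\item There is no infinite strictly ascending chain of irreducible, locally semiprimitive uniform lattices in $A$.

\item Every irreducible, locally primitive uniform lattice in $A$ is contained in a maximal discrete subgroup of $A$.

\end{enumerate}
\end{corollary}

\begin{remark}
{\em The hypothesis on the local actions cannot be omitted from Theorem~\ref{the: stabilizers}, from Theorem~\ref{the: conjugacy}
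or from part (1) of Corollary~\ref{cor: chains}.
For every $n \geq 2$, Theorem~1.1 of \cite{CV} provides a product of $n$ regular trees
that admits an infinite strictly ascending chain of irreducible vertex-transitive lattices.}
\end{remark}

\section{Commensurated lattices}

Since the graph $Y$ in Theorem~\ref{the: main} is arbitrary, we may build it out of cosets.
This leads to a statement about a single graph, in which nothing is assumed about the local actions of the lattice itself.

Let $\Lambda \leq \Aut(X)$ be a uniform lattice.
We say that $g \in \Aut(X)$ {\em commensurates $\Lambda$ with index at most $e$}
if $\Lambda \cap g\Lambda g^{-1}$ has index at most $e$ in both $\Lambda$ and $g\Lambda g^{-1}$.
Conjugation by such an element is an isomorphism between two subgroups of index at most $e$ in $\Lambda$.

\begin{theorem}\label{the: commensurated}
Let $X$ be a graph of valency at most $d$, and let $\Lambda \leq \Aut(X)$ be a uniform lattice with at most $m$ orbits.
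Let $g_{1}, \ldots, g_{l}$ commensurate $\Lambda$ with index at most $e$, and put $D = \max\{d,2le\}$.
Suppose that the group $\Gamma = \langle \Lambda, g_{1}, \ldots, g_{l} \rangle$ is locally semiprimitive and is not discrete.
Then each vertex stabilizer $\Lambda_{v}$ acts faithfully on $B(v,\rho(D,m))$.
In particular, its order is bounded in terms of $d$, $m$, $l$ and $e$.
\end{theorem}
\begin{proof}
Let $Y$ be the graph whose vertices are the cosets $\gamma\Lambda$, where $\gamma \in \Gamma$,
and in which distinct cosets $\gamma\Lambda$ and $\delta\Lambda$ are adjacent when $\gamma^{-1}\delta$ lies in one of the double cosets $\Lambda g_{i}^{\pm 1}\Lambda$.
It is connected because $\Lambda$ and the $g_{i}$ generate $\Gamma$.
Each of these double cosets is a union of at most $e$ cosets of $\Lambda$, and so $Y$ has valency at most $2le$.

The group $\Gamma$ acts transitively on $Y$, and the stabilizer of the vertex $w = \Lambda$ is $\Lambda$.
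Since $\Gamma$ acts faithfully on $X$, its diagonal action embeds it in $\Aut(X) \times \Aut(Y)$.
The stabilizer of $(v,w)$ is the finite group $\Lambda_{v}$, and the orbits of $\Gamma$ on $X \times Y$ correspond to those of $\Lambda$ on $X$.
Thus Theorem~\ref{the: main} applies, with $D$ in place of $d$.
An element of $\Lambda$ that fixes $B(v,\rho(D,m))$ also fixes $w$, and so it is the identity.
\end{proof}

\end{document}
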